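\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,times}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newenvironment{proof}{\par\noindent{\it Proof:}\ }{\hfill$\blacksquare$\par\medskip}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Sharp Spin Waves of Quantum Heisenberg Antiferromagnets at Fixed Spin}
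\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the ground state of the nearest--neighbor Heisenberg antiferromagnet on $\Z^d$, $d\ge2$, at any fixed spin $S$, in a weak staggered field $b$. The only hypothesis is that the spontaneous staggered magnetization $m$ is positive, which is known unless $d=2$ and $S=1/2$. We prove that the magnon is an asymptotically sharp excitation with the dispersion law of spin--wave theory. For wave vectors $k$ of order $\sqrt b$, the transverse dynamical structure factor concentrates at the single frequency $\Omega=\sqrt{(\rho|k|^2+mb)/\kappa}$, with weight $m^2/(2\kappa\Omega)$. The coefficients $\rho,\kappa$ may depend on $b$, but they stay between explicit positive constants. In particular, the dispersion becomes linear and isotropic as $|k|/\sqrt b$ grows. The limit $b\downarrow0$ is taken outside a set of logarithmic density zero. The proof rests on a Dyson equation, valid without exceptional set, which says that a weak field acts on the transverse response as a pure mass term.
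\end{abstract}

\tableofcontents

\section{Introduction}

The low--energy theory of antiferromagnets goes back to Anderson \cite{And} and Kubo \cite{Kubo}. It asserts that the excitations of a N\'eel ordered ground state are sharp spin waves with frequency $c|k|$. In its non--perturbative form \cite{HH,HN}, the theory predicts that the transverse susceptibility in a weak staggered field $b$ is
\begin{equation}\label{law}
\chi_b(k,\omega)\simeq\frac{m^2}{\kappa\omega^2+\rho|k|^2+mb}
\end{equation}
when $|k|^2$, $\omega^2$ and $b$ are small and comparable. Here $\omega$ is the imaginary frequency, $m$ is the order parameter, and $c^2=\rho/\kappa$. Formula (\ref{law}) has one pole in $\omega^2$, so one mode should carry the whole transverse response, even at small spin.

N\'eel order itself is well established \cite{DLS,NP,KLS,KT}, see the review \cite{BU}. It implies gapless excitations \cite{LPW}. The results closest to ours are those of Momoi \cite{Mom}, Stringari \cite{Str} and Koma \cite{Ko1,Ko2}. They combine infrared bounds with sum rules or trial states, and bound excitation energies by multiples of $|k|$. Bounds of this type are compatible with a broad continuum of frequencies at each $k$. Spin--wave theory has been justified for thermodynamic quantities of the \emph{ferromagnet} \cite{CGS,OAI}, whose ground state and one--magnon states are explicit. The analogous Bogoliubov spectrum of bosons has been derived in mean--field and Gross--Pitaevskii limits \cite{Sei,BBCS}. We know of no earlier proof, at any fixed $S$ in $d\ge2$, that the antiferromagnetic magnon is sharp.

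The aim of this paper is to prove (\ref{law}) and its consequences in real time. Let $\cS_{b,k}$ be the transverse dynamical structure factor of the infinite system. We show that, uniformly for $|k|=\mathcal O(\sqrt b)$ and $t=\mathcal O(1/\sqrt b)$,
\[
\int \e^{-i\nu t}\,\cS_{b,k}(\dd\nu)=\frac{m^2}{2\kappa_b\Omega_b(k)}\Big(\e^{-i\Omega_b(k)t}+o(1)\Big),\qquad
\Omega_b(k)^2=\frac{\rho_b|k|^2+mb}{\kappa_b},
\]
as $b\downarrow0$ outside a set of logarithmic density zero. No small parameter other than $b$ is used. The field is removed together with $k$, as in (\ref{law}). We do not treat the limit in which $b=0$ is set first, see Remark \ref{scope}.

Our spectral setup is taken from the work of Bru, de Siqueira Pedra and Hertling \cite{BPH} on electric conductivity. They view a response function as a spectral measure of the Liouvillean in the Duhamel scalar product. They then expand the driven system in the amplitude of the drive, with remainders that are uniform in the volume, so that an inequality for the driven system (positivity of the heat production) becomes a property of that measure. Our argument resembles this second step, with a different inequality:
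\begin{itemize}
\item A weak drive cannot make the local order parameter longer than $m$. We prove this for real \emph{and} for imaginary amplitudes (Proposition \ref{noenh}).
\item The two inequalities force the second--order term of the squared length to vanish. This is a Riccati equation for $b\mapsto\chi_b$ (Proposition \ref{ricc}). The uniform remainders come from the Lee--Yang theorem, whereas tree--decay bounds are used in \cite{BPH}.
\item By the Riccati equation, $\chi_b$ is asymptotically a resolvent in $b$. Its kernel is positive, so the inverse has a L\'evy--Khintchine representation. The jump part vanishes on almost all scales, and (\ref{law}) follows.
\end{itemize}
Several tools are borrowed. The Lee--Yang theorem we need belongs to the circle of results of \cite{Asa,SF,LS}. Lemma \ref{drive} (iii) is an instance of the Rayleigh inequality for stable polynomials \cite{BBL}. The entropy identity (\ref{entropy}) is of Donsker--Varadhan type \cite{DV}, and we use it in the manner of a one--block estimate \cite{GPV}. The bound on long--range order by the spontaneous magnetization goes back to Griffiths, see \cite{KT}.

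The principal statements are Theorem \ref{dyson} (Dyson equation) and Theorem \ref{main} (spin--wave law). The material is arranged in the following way:
\begin{itemize}
\item Section \ref{setup} defines the model and its spectral measures.
\item Sections \ref{secdyson} and \ref{secmain} state the two theorems.
\item Section \ref{proofs} contains their proofs.
\item Appendix \ref{app} proves the Lee--Yang theorem in the form used here.
\end{itemize}

\begin{notation}[Constants]\mbox{}\newline
The letter $D$ stands for a finite positive constant that may change from line to line. It depends only on $d$, $S$, $m$ and on the parameters shown as subscripts. The same convention applies to $\mathcal O(\cdot)$.
\end{notation}

\section{Setup of the Problem}\label{setup}

\subsection{Antiferromagnets on Lattices}

Fix $d\ge2$ and $S\in\mathbb N/2$. Let $\Lambda=(\Z/L\Z)^d$ with $L\ge4$ even, and let $S_x=(S^1_x,S^2_x,S^3_x)$ be spin--$S$ operators. Put $(-1)^x:=(-1)^{x_1+\dots+x_d}$, $n_x:=(-1)^xS_x$ and $n^\pm_x:=n^1_x\pm in^2_x$. For $b\in[0,1]$ the Hamiltonian is
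\[
H_b:=\sum_{\langle x,y\rangle}S_x\cdot S_y-b\sum_xn^1_x=-\sum_{\langle x,y\rangle}n_x\cdot n_y-b\sum_xn_x^1 ,
\]
where each nearest--neighbor bond is counted once. It is invariant under spin rotations about the first axis, under the lattice symmetries fixing the origin, and under the twisted shifts
\begin{equation}\label{shift}
(n^1_x,n^2_x,n^3_x)\mapsto(n^1_{x+e_j},n^2_{x+e_j},-n^3_{x+e_j}),\qquad j=1,\dots,d .
\end{equation}

The \emph{configuration basis} is the joint eigenbasis of the $S^3_x$, labeled by $\eta\in\{-S,\dots,S\}^\Lambda$, with signs chosen so that all $n_x^\pm$ have non--negative entries. Their non--zero entries are then at least $1$. In this basis $-H_b$ has non--negative off--diagonal entries and is irreducible for $b>0$. Hence the ground state $\Psi_b$ is simple. We denote its energy by $E_b$ and its expectation by $\langle\cdot\rangle_b$, and we set $m_b:=\langle n^1_0\rangle_b$.

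The function $e(b):=\lim_LE_b/|\Lambda|$ is concave, and
\[
m:=-e'(0+)
\]
is the spontaneous staggered magnetization. By concavity, $m_b$ increases with $b$, and its limit points as $L\to\infty$ lie in $[m,-e'(b+)]$. This interval shrinks to $\{m\}$ as $b\downarrow0$.

\emph{We assume throughout that $m>0$.} This is a theorem for all $(d,S)\ne(2,1/2)$: long--range order holds in these cases \cite{DLS,NP,KLS,BU}, and it implies $m>0$ \cite{KT}.

\subsection{Spectral Measures of the Transverse Response}

Let $b>0$ and $X:=H_b-E_b$. For $k\in(2\pi/L)\Z^d$ put $\phi_k:=|\Lambda|^{-1/2}\sum_x\e^{ik\cdot x}n^2_x$. By symmetry, $\phi_k\Psi_b\perp\Psi_b$. The \emph{dynamical structure factor} $\cS_{b,k}$ is the spectral measure of $X$ in the vector $\phi_k\Psi_b$, that is,
\[
\big\langle \e^{itH_b}\phi_k^*\e^{-itH_b}\phi_k\big\rangle_b=\int_0^\infty\e^{-i\nu t}\,\cS_{b,k}(\dd\nu).
\]
The component $n^3$ gives the same measure.

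On centered observables, the zero--temperature limit of the Duhamel scalar product of \cite{BPH} is
\[
(A,B)_\sim=\langle A\Psi_b,X^{-1}B\Psi_b\rangle+\langle B^*\Psi_b,X^{-1}A^*\Psi_b\rangle .
\]
The spectral measure of the Liouvillean $[H_b,\cdot\,]$ for $\phi_k$ in this scalar product, folded onto $(0,\infty)$, is
\[
\mu_{b,k}(\dd\nu):=\frac2\nu\,\cS_{b,k}(\dd\nu).
\]
For $p=(k,\omega)$ with $\omega\in\R$, the \emph{transverse susceptibility} is
\begin{equation}\label{chi}
\chi_b(p):=\int\frac{\nu^2}{\nu^2+\omega^2}\,\mu_{b,k}(\dd\nu)=\sum_x\int_\R G_b(x,\tau)\cos(k\cdot x+\omega\tau)\,\dd\tau ,
\end{equation}
where $G_b(x,\tau):=\langle n^2_0\,\e^{-|\tau|X}n^2_x\rangle_b$.

\subsection{Thermodynamic Limit}

\begin{lemma}[Infinite--volume spectral measures]\label{limit}\mbox{}\newline
Every sequence $L\to\infty$ has a subsequence along which $m_b$, $\chi_b(k_L,\omega)$, $\mu_{b,k_L}$ and $\cS_{b,k_L}$ converge (the measures weakly), for all $b\in(0,1]$, all $\omega$ and all $k_L\to k\in\R^d$. The limit $\chi_b(p)$ is continuous in $(b,p)$ and satisfies the first equality of (\ref{chi}).
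\end{lemma}
\begin{proof}
See the end of Section \ref{secdrive}.
\end{proof}

We fix such a subsequence and keep the same symbols for the limits. Sections \ref{secdyson}, \ref{secmain} and \ref{secLK} concern these infinite--volume objects.

\section{Dyson Equation in Weak Fields}\label{secdyson}

Rotation invariance gives the exact identity $1/\chi_b(0)=b/m_b$. The first theorem says that the field enters in the same way at all momenta of order $\sqrt b$.

\begin{theorem}[A weak field is a mass term]\label{dyson}\mbox{}\newline
For every $M\ge1$, as $b\downarrow0$,
\[
\frac1{\chi_{b'}(p)}-\frac1{\chi_b(p)}=\frac{b'-b}m+o(b),
\]
uniformly for $b'\in[b/M,Mb]$ and $|p|^2\le Mb$.
\end{theorem}
\begin{proof}
See Section \ref{secricc}.
\end{proof}

It is therefore natural to subtract the mass and to rescale. We define
\begin{equation}\label{Gamma}
\Gamma_b(p):=\frac1{b\,\chi_b(\sqrt b\,p)}-\frac1{m_b},\qquad p\in\R^{d+1}.
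\end{equation}

\section{Spin--Wave Law}\label{secmain}

The coefficients of (\ref{law}) are read off from one spatial and one temporal value of the response:
\[
\rho_b:=m^2\,\Gamma_b(e_1,0),\qquad\kappa_b:=m^2\,\Gamma_b(0,1),\qquad
\Omega_b(k):=\sqrt{\frac{\rho_b|k|^2+mb}{\kappa_b}} .
\]
A measurable set $\mathfrak B\subset(0,1]$ has \emph{logarithmic density one} if
\[
\lim_{\varepsilon\downarrow0}\ \frac1{\log(1/\varepsilon)}\int_{\mathfrak B\cap[\varepsilon,1]}\frac{\dd b}b=1 .
\]

\begin{theorem}[Sharp spin waves]\label{main}\mbox{}\newline
There is a set $\mathfrak B$ of logarithmic density one such that the following holds for all $M,\delta>0$, as $b\downarrow0$ in $\mathfrak B$, uniformly for $|k|,|\omega|\le M\sqrt b$ and $|t|\le M/\sqrt b$.\newline
\emph{(i)} Single pole:
\[
\chi_b(k,\omega)=\frac{m^2\,(1+o(1))}{\kappa_b\omega^2+\rho_b|k|^2+mb}.
\]
\emph{(ii)} Non--degeneracy: all limit points $(\rho,\kappa)$ of $(\rho_b,\kappa_b)$ satisfy
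\[
m^2\le\rho\le2S^2,\qquad\frac{m^2}{8dS^2}\le\kappa\le\frac1{4d}.
\]
\emph{(iii)} Sharpness: with $\Omega=\Omega_b(k)$,
\[
\cS_{b,k}(\R)=\frac{m^2\,(1+o(1))}{2\kappa_b\Omega},\qquad
\frac{\cS_{b,k}(\{\nu:|\nu-\Omega|>\delta\Omega\})}{\cS_{b,k}(\R)}=o(1).
\]
\emph{(iv)} Undamped propagation:
\[
\int\e^{-i\nu t}\,\cS_{b,k}(\dd\nu)=\frac{m^2}{2\kappa_b\Omega}\big(\e^{-i\Omega t}+o(1)\big).
\]
\end{theorem}
\begin{proof}
See Section \ref{secLK}.
\end{proof}

At $k=0$ the peak sits at $\sqrt{mb/\kappa_b}$, the antiferromagnetic resonance frequency. At the other end of the range, the field drops out.

\begin{corollary}[Linear dispersion]\mbox{}\newline
There is a function $M(b)\to\infty$ with the following property. If $b\downarrow0$ in $\mathfrak B$, $|k|/\sqrt b\to\infty$ and $|k|\le M(b)\sqrt b$, then the normalized law of $\nu/(c_b|k|)$ under $\cS_{b,k}$ tends to the unit mass at $1$, where $c_b:=\sqrt{\rho_b/\kappa_b}$. Moreover,
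\[
\cS_{b,k}(\R)=\frac{m^2\,(1+o(1))}{2\sqrt{\rho_b\kappa_b}\;|k|},\qquad
2\sqrt d\,m-o(1)\le c_b\le\frac{4\sqrt d\,S^2}m+o(1).
\]
\end{corollary}
\begin{proof}
By a diagonal argument, Theorem \ref{main} (iii) stays true if $M=M(b)$ diverges slowly enough. Now use (ii).
\end{proof}

\begin{remark}[Scope]\label{scope}\mbox{}\newline
We do not prove that the exceptional set is empty or that $c_b$ converges as $b\downarrow0$. Of course, $c_b$ converges along suitable sequences in $\mathfrak B$. Nor do we treat fields that are arbitrarily small compared with $|k|^2$. For $d=2$ and $S=1/2$, the theorems are conditional on $m>0$.
\end{remark}

\section{Technical Proofs}\label{proofs}

In Sections \ref{secapriori}--\ref{secricc} the torus is finite, and $b\in(0,1]$. We write $\varepsilon(k):=2\sum_j(1-\cos k_j)$ and $\boldsymbol\pi:=(\pi,\dots,\pi)$.

\subsection{Moments of the Spectral Measure}\label{secapriori}

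We use the infrared bound of Dyson, Lieb and Simon \cite[Section 6]{DLS}:
\begin{equation}\label{IR}
\chi_b(k,0)\le1/\varepsilon(k),\qquad k\ne0 .
\end{equation}
The field term is invariant under the antilinear reflections $n^a_x\mapsto n^a_{rx}$ in planes bisecting bonds. Their proof therefore applies unchanged for $b>0$, see also \cite{Ko1}.

\begin{lemma}[A priori bounds]\label{apriori}\mbox{}\newline
\emph{(i)} $G_b\ge0$ and $\chi_b(0)=m_b/b$. Thus $b\chi_b/m_b$ is the characteristic function of a probability measure on $(-L/2,L/2]^d\times\R$.\newline
\emph{(ii)} $\omega^2\chi_b(k,\omega)\le\int\nu^2\mu_{b,k}(\dd\nu)\le bm_b+8dS^2$.\newline
\emph{(iii)} For $k\neq\boldsymbol\pi$,
\[
\frac{m_b^2}{\chi_b(k,\omega)}\le bm_b+2S^2\varepsilon(k)+\frac{\omega^2}{\varepsilon(k+\boldsymbol\pi)} .
\]
\emph{(iv)} If $m_b\ge m/2$, the measure in \emph{(i)} has second moment at most $D/b$.
\end{lemma}
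\begin{proof}
Put $A_k:=|\Lambda|^{-1/2}\sum_x\e^{ik\cdot x}S^3_x$. Then $A_k\Psi_b\perp\Psi_b$ and $\langle[\phi_k,A_k^*]\rangle_b=im_b$. All spectral measures below are invariant under $k\mapsto-k$.

(i) Positivity is Lemma \ref{griff}. From $[H_b,A_0]=ib\phi_0$ we get $b\chi_b(0)=2\Im\langle\phi_0\Psi_b,A_0\Psi_b\rangle=m_b$.

(ii) For a bond $h=S_x\cdot S_y$ and $Y=\alpha S_x^a+\alpha'S^a_y$, one has
\[
[Y^*,[h,Y]]=|\alpha-\alpha'|^2\sum_{c\ne a}n^c_xn^c_y .
\]
The field contributes $bm_b$ to both double commutators below. Hence
\begin{align*}
\int\nu^2\mu_{b,k}(\dd\nu)=\langle[\phi_k^*,[H_b,\phi_k]]\rangle_b&\le bm_b+2S^2\varepsilon(k+\boldsymbol\pi),\\
2\langle A_k\Psi_b,XA_k\Psi_b\rangle=\langle[A_k^*,[H_b,A_k]]\rangle_b&\le bm_b+2S^2\varepsilon(k).
\end{align*}

(iii) Apply the Cauchy--Schwarz inequality to the two terms of $\langle[\phi_k,A_k^*]\rangle_b$, with the weights $X/(X^2+\omega^2)$ and $X+\omega^2X^{-1}$. This gives
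\[
m_b^2\le\chi_b(k,\omega)\big(2\langle A_k\Psi_b,XA_k\Psi_b\rangle+\omega^2(A_k,A_k)_\sim\big).
\]
Since $S^3_x=(-1)^xn^3_x$, we have $(A_k,A_k)_\sim=\chi_b(k+\boldsymbol\pi,0)$. Now use (\ref{IR}).

(iv) By (iii), $1-b\chi_b(p)/m_b\le D|p|^2/b$ for $p=(0,\omega)$ and for $p=(2\pi e_j/L,0)$. In the first case let $\omega\to0$. In the second, use $1-\cos(2\pi x_j/L)\ge8x_j^2/L^2$.
\end{proof}

\subsection{Uniform Bounds for Driven Systems}\label{secdrive}

For $\beta<\infty$ and a continuous field $h:\Lambda\times[0,\beta]\to\mathbb C^3$, let
\begin{equation}\label{Z}
K(\tau):=-H_0+\sum_xh_x(\tau)\cdot n_x,\qquad\partial_\tau U(\tau,\sigma)=K(\tau)U(\tau,\sigma),\quad U(\sigma,\sigma)=\mathbf 1,
\end{equation}
and $Z:=\Tr U(\beta,0)$. We write $\langle O_1(\tau_1)\cdots O_j(\tau_j)\rangle$ for the trace with the operators $O_i$ inserted at the times $\tau_i$, divided by $Z$. Our drives are
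\begin{equation}\label{h}
h_x(\tau)=b\,\big(e_1+\zeta\,g(x,\tau)\,e_a\big),\qquad a\in\{2,3\},\quad|\zeta|<1,
\end{equation}
with $g$ real and $|g|\le1$. Proposition \ref{LY} applies to all of them.

We call a drive \emph{positive} if $|\zeta|\le1/2$ and either $a=2$, $\zeta\in i\R$, or $a=3$, $\zeta\in\R$. In both cases
\[
h_x\cdot n_x=f_x^+n_x^++f_x^-n_x^-+h^3_xn^3_x,\qquad0<f_x^\pm\le b,\quad h_x^3\in[-b,b].
\]
Thus $K$ is real in the configuration basis, with non--negative off--diagonal entries.

\begin{lemma}[Consequences of the Lee--Yang theorem]\label{drive}\mbox{}\newline
The following holds uniformly in $b$, $L$, $\beta$ and $g$.\newline
\emph{(i)} The vector $u_x(\tau):=\langle n_x(\tau)\rangle$ is holomorphic in $|\zeta|<1$ and bounded by $D$ for $|\zeta|\le3/4$.\newline
\emph{(ii)} For a positive drive, the expectation of any product of $j$ operators $n^\pm_{x_i}(\tau_i)$ lies in $[0,D_j]$.\newline
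\emph{(iii)} For a positive drive and $x\ne y$, $\langle n^+_x(\tau)n^-_y(\tau)\rangle\ge\langle n^+_x(\tau)\rangle\langle n^-_y(\tau)\rangle$.
\end{lemma}
\begin{proof}
If a polynomial has no zero in $\Re z>0$, its logarithmic derivative has non--negative real part wherever $\Re z\ge0$ and the polynomial does not vanish. Also, a holomorphic function $f$ on the unit disc with $\Re f\ge0$ obeys $|f(\zeta)|\le7|f(0)|$ for $|\zeta|\le3/4$.

(i) Insert $\exp(z(n^1_x\pm in^c_x))$ with $c\in\{2,3\}$. This is a polynomial in $z$. Proposition \ref{LY} and the first fact, at $z=0$, give $\Re(u^1_x\pm iu^c_x)\ge0$. Since $|u^1_x\pm iu_x^c|\le S$ at $\zeta=0$, the second fact proves (i).

(ii) Let $Z(\zeta;z)$ be the trace with the factors $\exp(z_in^\pm_{x_i})$ inserted, where $z\in[0,1]^j$. As before, $\partial_{z_i}\log Z(\zeta;z)$ has non--negative real part for $|\zeta|<1$. At $\zeta=0$ we have $Z(0;z)\ge Z(0;0)$ by positivity of the entries, and $|\partial_{z_i}Z(0;z)|\le D_jZ(0;0)$ by H\"older's inequality for traces. Hence $|\partial_{z_i}\log Z(\zeta;z)|\le D_j$ for $|\zeta|\le3/4$. Integrating in $z$ gives $|Z(\zeta;1,\dots,1)|\le D_j|Z(\zeta;0)|$. For a positive drive, this bounds the expectation in question, because $n^\pm\le\exp(n^\pm)$ entrywise.

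(iii) Let $Z(z,z')$ be the trace with $\exp(zn^+_x)\exp(z'n_y^-)$ inserted. It is a real polynomial. A rotation about the third axis multiplies $f^+,z$ by $\e^{i\alpha}$ and $f^-,z'$ by $\e^{-i\alpha}$, and it leaves the trace unchanged. For $|\alpha|<\pi/2$ the rotated field still satisfies the hypothesis of Proposition \ref{LY}. Taking $\alpha$ close to $-\pi/2$, we see that $Z(z,z')\ne0$ whenever $\Im z>0>\Im z'$.

So, for small $z'$ with $\Im z'<0$, all zeros of $Z(\cdot,z')$ lie in the closed lower half--plane, and $\Im\partial_z\log Z(0,z')\le0$. This function of $z'$ is real on the real axis. Therefore $\partial_{z'}\partial_z\log Z(0,0)\ge0$, which is the assertion.
\end{proof}

From now on we fix $p=(k,\omega)$ and take
\[
g(x,\tau):=\cos(k\cdot x+\omega\tau),\qquad\beta=NT,\quad N\in\mathbb N,
\]
where $T:=2\pi/|\omega|$, or $T:=1$ if $\omega=0$. The space--time mean $\overline{g^2}$ of $g^2$ equals $1/2$ or $1$.

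Let $\ell<L$ be even. We write $B$ for a translate of $\{0,\dots,\ell-1\}^d$ by a vector of $2\Z^d$, and $\Av$ for the average over all such $B$ and over $\tau\in[0,T]$. Put $n_B:=\ell^{-d}\sum_{x\in B}n_x$ and $u_B:=\langle n_B(\tau)\rangle$. The squared length of the local order parameter is
\[
F(\zeta):=\Av\big[(u^1_B)^2+(u^2_B)^2+(u_B^3)^2\big],
\]
without complex conjugation. By a rotation about the first axis, $F$ is \emph{the same function} for $a=2$ and $a=3$.

\begin{lemma}[Second--order expansion]\label{expand}\mbox{}\newline
One has $|b^2\partial_b\chi_b(p)|\le D$. For $|\zeta|\le1/2$, every limit point of $F(\zeta)$ as $N\to\infty$ equals
\[
m_b^2+\zeta^2\,\overline{g^2}\,b^2\big(m_b\,\partial_b\chi_b(p)+\chi_b(p)^2\big)+\mathcal O(\ell|k|)+\mathcal O(|\zeta|^4).
\]
\end{lemma}
\begin{proof}
Take $a=2$. A rotation by $\pi$ about the first axis shows that $u^1$ is even in $\zeta$ and that $u^2,u^3$ are odd. By Lemma \ref{drive} (i) and Cauchy's estimates, their Taylor coefficients of any fixed order are uniformly bounded, and the remainder of $F$ after second order is $\mathcal O(|\zeta|^4)$. Let $\chi$ denote the susceptibility at inverse temperature $\beta$. We compute the three contributions of order $\zeta^2$.

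The linear coefficient of $u^2_x(\tau)$ is $b\chi(p)g(x,\tau)$, with $|b\chi(p)|\le D$. The function $g$ varies by $\mathcal O(\ell|k|)$ on $B$. So the second component contributes $b^2\chi(p)^2\,\overline{g^2}+\mathcal O(\ell|k|)$.

With $\theta=\zeta b$, the quadratic term of $\log Z$ is $\frac12\theta^2\beta|\Lambda|\,\overline{g^2}\chi(p)$. The mean of $u^1$ is $(\beta|\Lambda|)^{-1}\partial_b\log Z$, taken at fixed $\theta$. Its coefficient of $\zeta^2$ is thus $\frac12b^2\,\overline{g^2}\,\partial_b\chi(p)$. This gives the contribution of the first component, and also the bound on $\partial_b\chi$.

Let $v[g](x,\tau)$ be the linear coefficient of $u^3_x(\tau)$. It is linear in $g$ and bounded by $D\|g\|_\infty$. By (\ref{shift}),
\[
v[g](x,\tau)+v[g](x+e_1,\tau)=v[g-g(\cdot+e_1,\cdot)](x,\tau)=\mathcal O(|k|).
\]
As $\ell$ is even, the third component contributes $\mathcal O(|k|)$.

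Finally, at fixed $L$ the ground state is simple and isolated, locally uniformly in $b>0$. So the magnetization, $\chi$ and $\partial_b\chi$ converge to their ground--state values as $N\to\infty$.
\end{proof}

\noindent\emph{Proof of Lemma \ref{limit}:} Restrict $b$ to a compact subset of $(0,1]$. Then $m_b\ge m/2$ for large $L$. By Lemmata \ref{apriori} (iv) and \ref{expand}, $\chi_b(p)$ is Lipschitz in $(b,p)$, uniformly in $L$. The Arzel\`a--Ascoli theorem provides the subsequence. The measures $\mu_{b,k_L}$ have bounded mass and bounded second moment. Any weak limit point satisfies (\ref{chi}) for $\omega\ne0$ and has mass $\chi_b(k,0)$. It has no atom at $0$, since $\chi_b$ is continuous at $\omega=0$. So it is unique, by uniqueness of Stieltjes transforms. The second--moment bound then gives the convergence of $\cS=\nu\mu/2$.\hfill$\blacksquare$

\subsection{Weak Drives Do Not Enhance the Order}

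Consider a positive drive, extended periodically in time. The matrix $U(T,0)$ has strictly positive entries. Let $\Theta$ be its Perron--Frobenius eigenvalue, with positive right and left eigenvectors $\sR(0)$ and $\sL(0)$ normalized by $\langle\sL(0),\sR(0)\rangle=1$. Extend them to all times by
\[
\partial_\tau\sR=K\sR,\qquad\partial_\tau\sL=-K^{\mathsf T}\sL .
\]
As $N\to\infty$, $\langle O(\tau)\rangle$ tends to $\langle\sL(\tau),O\sR(\tau)\rangle$, and similarly for several times. Lemma \ref{drive} remains true in this limit.

The drive is in general neither self--adjoint nor constant in time, so these functionals need not be states. The next proposition nevertheless controls them on the rotation--invariant observable $n_B\cdot n_B$.

\begin{proposition}[No enhancement of order]\label{noenh}\mbox{}\newline
Every sequence of positive drives with $b_j\to0$ and $L_j\to\infty$ has a subsequence along which
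\[
\limsup_{\ell\to\infty}\ \limsup_{j\to\infty}\ \Av\,\langle\sL,(n_B\cdot n_B)\,\sR\rangle\le m^2 .
\]
\end{proposition}
\begin{proof}
We compare with the unit vector $\psi(\eta):=\sqrt{\sL(\eta)\sR(\eta)}$. Put $r:=\sqrt{\sR/\sL}$ and $\alpha(\eta,\eta'):=\log r(\eta')-\log r(\eta)$, so that
\[
\sL(\eta)\sR(\eta')=\psi(\eta)\psi(\eta')\,\e^{\alpha(\eta,\eta')}.
\]

\emph{Step 1: An entropy identity.} The equations for $\sL$ and $\sR$ give
\[
\sum_\eta\psi^2\,\partial_\tau\log r=\langle\sL,K\sR\rangle,\qquad
\sum_\eta(\partial_\tau\psi^2)\log r=-\sum_{\eta,\eta'}\sL(\eta)K(\eta,\eta')\sR(\eta')\,\alpha(\eta,\eta').
\]
After one period, $\psi$ is unchanged and $r$ is multiplied by $\Theta$. Let
\[
q(\alpha):=1-\e^\alpha(1-\alpha)=\int_0^\alpha v\e^v\,\dd v\ge0 .
\]
Adding the two identities and integrating, we obtain
\begin{equation}\label{entropy}
\log\Theta=\int_0^T\Big(\langle\psi,K\psi\rangle-\sum_{\eta\ne\eta'}K(\eta,\eta')\,\psi(\eta)\psi(\eta')\,q(\alpha(\eta,\eta'))\Big)\dd\tau .
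\end{equation}
Entrywise, $K\ge-H_0-bS|\Lambda|\mathbf 1$. Hence $\log\Theta\ge-T(E_0+bS|\Lambda|)$. Also $\|K+H_0\|\le Db|\Lambda|$.

Call a \emph{move in $B$} a pair of configurations connected by some $n^+_xn^-_y$ with nearest neighbors $x,y\in B$. The corresponding entry of $K$ is at least $1/2$. Let $\mathcal D_B$ be the sum of $\psi(\eta)\psi(\eta')q(\alpha(\eta,\eta'))$ over all moves in $B$. Then (\ref{entropy}) yields
\begin{equation}\label{small}
\Av\langle\psi,(H_0-E_0)\psi\rangle\le Db|\Lambda|,\qquad\Av\mathcal D_B\le D_\ell\,b .
\end{equation}

\emph{Step 2: Regularity of $\sL$ and $\sR$.} Fix $B$ and $\tau$. A \emph{class} $\cC$ is a maximal set of configurations that agree outside $B$ and have the same value of $\sum_{x\in B}\eta_x$. Any two elements of a class are joined by at most $J=J(\ell)$ moves in $B$. Set
\[
W_\cC:=\max_\cC\sL\cdot\max_\cC\sR .
\]
Any two configurations that agree outside $B$ are connected, with matrix element at least $1$, by one of finitely many monomials $\Pi$ in the operators $n_x^\pm$, $x\in B$. Therefore, for every vector $Y$ with non--negative entries,
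\begin{equation}\label{mono}
\sum_\cC\max_\cC\sL\cdot\max_\cC Y\le\sum_\Pi\langle\sL,\Pi Y\rangle .
\end{equation}
By Lemma \ref{drive} (ii), $\sum_\cC W_\cC\le D_\ell$.

Let $K_B$ be the sum of those off--diagonal terms of $K$ that act on at least one site of $B$. For $s\in(0,1]$, let $\sR^s$ be the result of evolving $\sR(\tau-s)$ up to time $\tau$ with the generator $K-K_B$. Duhamel's formula gives, entrywise,
\[
0\le\sR-\sR^s\le\int_{\tau-s}^\tau U(\tau,\sigma)K_B(\sigma)\sR(\sigma)\,\dd\sigma .
\]
Using (\ref{mono}) and Lemma \ref{drive} (ii) again, we get
\begin{equation}\label{jumps}
\sum_\cC\max_\cC\sL\cdot\max_\cC(\sR-\sR^s)\le D_\ell\,s .
\end{equation}

Now expand both evolutions on $[\tau-s,\tau]$ in their off--diagonal terms, that is, as integrals over jump paths. A path contributing to $\sR^s(\eta)$ is constant inside $B$. Given $\tilde\eta$ in the class of $\eta$, insert into this path, at arbitrary ordered times, a fixed sequence of $i\le J$ moves in $B$ that turns $\eta$ into $\tilde\eta$. The new path contributes to $\sR(\tilde\eta)$. The old jumps keep their weights, and the diagonal weight changes by a factor at least $\e^{-D_\ell}$. The inserted jumps contribute at least $2^{-i}s^i/i!$. Consequently,
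\begin{equation}\label{harnack}
\sR(\tilde\eta)\ge2\delta\,\sR^s(\eta),\qquad\delta:=s^J/D_\ell<1 .
\end{equation}

Suppose that $\min_\cC\sR<\delta\max_\cC\sR$, and let $\eta$ maximize $\sR$ on $\cC$. By (\ref{harnack}), $\sR^s(\eta)<\sR(\eta)/2$. Thus $\max_\cC\sR\le2\max_\cC(\sR-\sR^s)$. By (\ref{jumps}), the sum of $W_\cC$ over such classes is at most $D_\ell s$. The same argument on $[\tau,\tau+s]$ applies to $\sL$.

Call $\cC$ \emph{regular} if $\min_\cC\sR\ge\delta\max_\cC\sR$ and $\min_\cC\sL\ge\delta\max_\cC\sL$. We have shown that
\begin{equation}\label{irreg}
\sum_{\cC\text{ not regular}}W_\cC\le D_\ell\,s .
\end{equation}

\emph{Step 3: Replacement of $(\sL,\sR)$ by $\psi$.} For $\eta,\eta'$ in any class, both $\sL(\eta)\sR(\eta')$ and $\psi(\eta)\psi(\eta')$ are at most $W_\cC$. On a regular class we have in addition
\[
\psi(\eta)\psi(\eta')\ge\delta^2W_\cC,\qquad|\alpha|\le\log(1/\delta),\qquad q(\alpha)\ge\delta\alpha^2/2 .
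\]
Let $\alpha_\cC$ be the maximum of $|\alpha|$ over the moves in $\cC$. These bounds give $\sum_{\cC\text{ regular}}W_\cC\alpha_\cC^2\le2\delta^{-3}\mathcal D_B$. Since $\alpha$ is additive along paths, any $\eta,\eta'$ in a regular class satisfy
\[
|\sL(\eta)\sR(\eta')-\psi(\eta)\psi(\eta')|\le W_\cC\,|1-\e^{-\alpha(\eta,\eta')}|\le\delta^{-1}J\,W_\cC\,\alpha_\cC .
\]
The operator $n_B\cdot n_B$ connects only configurations in the same class. By (\ref{irreg}) and the Cauchy--Schwarz inequality,
\[
\big|\langle\sL,(n_B\cdot n_B)\sR\rangle-\langle\psi,(n_B\cdot n_B)\psi\rangle\big|\le D_\ell\,s+D_{\ell,s}\,\mathcal D_B^{1/2}.
\]
Take the average, use (\ref{small}), and let first $j\to\infty$ and then $s\to0$. For every $\ell$, the averaged difference tends to zero.

\emph{Step 4: Order in ground states.} Average the state $\langle\psi,\cdot\,\psi\rangle$ over $\tau$ and over translations by $2\Z^d$. Along a subsequence, the result converges locally to a $2\Z^d$--periodic state $\varrho$ of the infinite system. By (\ref{small}), its energy density for $H_0$ is $e(0)$, which is the minimal value. So almost all components of its ergodic decomposition \cite[Section 4.3]{BR} have energy density $e(0)$.

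Let $v\in\R^3$ be the mean of $n_x$ over a period cell in such a component. Rotate the component so that $v=|v|e_1$, and use it as a trial state for $H_b$. This gives $e(b)\le e(0)-b|v|$ for all $b>0$, that is, $|v|\le m$. By ergodicity, the expectation of $n_B\cdot n_B$ in this component tends to $|v|^2$ as $\ell\to\infty$. By dominated convergence, $\lim_\ell\varrho(n_B\cdot n_B)\le m^2$. Together with Step 3, this proves the proposition.
\end{proof}

\subsection{Riccati Equation}\label{secricc}

\begin{proposition}[Rigidity of the order parameter]\label{ricc}\mbox{}\newline
Consider a sequence $(b_j,L_j,p_j)$ along which $b\to0$, $L\to\infty$, $k\to0$ and $m_b\to m$. Then
\[
b^2\big(m_b\,\partial_b\chi_b(p)+\chi_b(p)^2\big)\longrightarrow0 .
\]
\end{proposition}
\begin{proof}
For a positive drive, $\sL\sR$ is a probability distribution and $n^3_B$ is diagonal. Hence $(u_B^3)^2\le\langle(n_B^3)^2\rangle$. For $x\ne y$, Lemma \ref{drive} (iii) gives
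\[
u^1_xu^1_y+u^2_xu^2_y=\tfrac12\big(\langle n_x^+\rangle\langle n_y^-\rangle+\langle n_x^-\rangle\langle n^+_y\rangle\big)\le\langle n^1_xn^1_y+n^2_xn^2_y\rangle .
\]
The terms with $x=y$ are bounded. Therefore
\begin{equation}\label{FG}
\lim_{N\to\infty}F(\zeta)\le\Av\langle\sL,(n_B\cdot n_B)\sR\rangle+D\ell^{-d}.
\end{equation}
This holds for real $\zeta$, by taking $a=3$, and for imaginary $\zeta$, by taking $a=2$.

The sequence $\overline{g^2}\,b^2(m_b\partial_b\chi_b+\chi_b^2)$ is bounded. Pass to a subsequence along which it converges to some $\mathcal R\in\R$. Fix $\zeta$ real or imaginary with $|\zeta|\le1/2$, and pass to the further subsequence of Proposition \ref{noenh}. Insert Lemma \ref{expand} into (\ref{FG}), and let $j\to\infty$ and then $\ell\to\infty$. The result is
\[
m^2+\zeta^2\mathcal R\le m^2+D|\zeta|^4 .
\]
Both signs of $\zeta^2$ are allowed, so $|\mathcal R|\le D|\zeta|^2$. Letting $\zeta\to0$ gives $\mathcal R=0$.
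\end{proof}

\noindent\emph{Proof of Theorem \ref{dyson}:} Let $|p|^2\le2M^2b$, with $b$ small and $L$ large. By Lemma \ref{apriori} (iii), $b\chi_b(p)\ge1/D_M$. Hence the quantity
\[
\partial_b\frac1{\chi_b(p)}-\frac1{m_b}=-\frac{b^2(m_b\partial_b\chi_b+\chi_b^2)}{m_b\,(b\chi_b)^2}
\]
is bounded by $D_M$. We claim that
\[
\lim_{b\downarrow0}\ \limsup_{L\to\infty}\ \sup_{|p|^2\le2M^2b}\Big|\partial_b\frac1{\chi_b(p)}-\frac1m\Big|=0 .
\]
Otherwise we could choose $b_j\to0$, then $L_j$ so large that $m_{b_j}\to m$, and then $p_j$, in contradiction with Proposition \ref{ricc}. Now integrate from $b$ to $b'$ at fixed $p$, and let $L\to\infty$ by means of Fatou's lemma.\hfill$\blacksquare$

\subsection{From the Dyson Equation to a Single Pole}\label{secLK}

We now work in infinite volume, where Lemma \ref{apriori} and (\ref{IR}) remain valid. By Lemma \ref{apriori} (i) and (iii), for $p=(k,\omega)$ in a bounded set and $b\downarrow0$,
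\begin{equation}\label{upper}
0\le m^2\,\Gamma_b(p)\le2S^2|k|^2+\frac{\omega^2}{4d}+o(1).
\end{equation}
By Lemma \ref{apriori} (iv), the functions $b\chi_b(\sqrt b\,\cdot)$ are uniformly Lipschitz. So every sequence $b\downarrow0$ has a subsequence along which $\Gamma_b$ converges locally uniformly. We call the limits \emph{scaling limits}.

\begin{lemma}[L\'evy--Khintchine form]\label{LK}\mbox{}\newline
Every scaling limit has the form
\[
\Gamma(p)=p\cdot Qp+\int(1-\cos p\cdot y)\,\mathfrak n(\dd y),
\]
with a matrix $Q\ge0$ and a positive measure $\mathfrak n$ on $\R^{d+1}\setminus\{0\}$.
\end{lemma}
\begin{proof}
Fix $\lambda>0$. By Theorem \ref{dyson}, along the subsequence,
\[
\frac{\lambda b}{m_{\lambda b}}\,\chi_{\lambda b}(\sqrt b\,p)\longrightarrow f_\lambda(p):=\frac1{1+m\Gamma(p)/\lambda}.
\]
By Lemma \ref{apriori} (i), $f_\lambda$ is positive definite. Hence
\[
\frac\lambda m\,(1-f_\lambda)=\frac\Gamma{1+m\Gamma/\lambda}
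\]
is negative definite in the sense of Schoenberg. So is its limit $\Gamma$ as $\lambda\to\infty$. Every real continuous negative definite function vanishing at $0$ has the stated form \cite[\S\S7 and 18]{BF}.
\end{proof}

\begin{lemma}[Absence of jumps on almost all scales]\label{nojump}\mbox{}\newline
There is a set $\mathfrak B$ of logarithmic density one such that $\mathfrak n=0$ for every scaling limit taken along $\mathfrak B$.
\end{lemma}
\begin{proof}
Put $\gamma(b):=\int_{|p|\le1}\Gamma_b(p)\,\dd p$ and $\Delta(b):=\gamma(b)-\gamma(4b)$. By (\ref{upper}), $\gamma$ is bounded on some interval $(0,4b_0]$. Theorem \ref{dyson} gives $\Gamma_{4b}(p)=\Gamma_b(2p)/4+o(1)$ for $|p|\le1$. Since
\[
(1-\cos\theta)-\tfrac14(1-\cos2\theta)=\tfrac12(1-\cos\theta)^2,
\]
along any subsequence defining a scaling limit we have
\begin{equation}\label{defect}
\Delta(b)\longrightarrow\frac12\int\!\!\int_{|p|\le1}(1-\cos p\cdot y)^2\,\dd p\ \mathfrak n(\dd y).
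\end{equation}
The inner integral is strictly positive for $y\neq0$. So the limit is non--negative, and it vanishes only if $\mathfrak n=0$. In particular, the negative part of $\Delta(b)$ tends to zero as $b\downarrow0$.

On the other hand,
\[
\int_\varepsilon^{b_0}\Delta(b)\,\frac{\dd b}b=\int_\varepsilon^{4\varepsilon}\gamma(b)\,\frac{\dd b}b-\int_{b_0}^{4b_0}\gamma(b)\,\frac{\dd b}b
\]
stays bounded as $\varepsilon\downarrow0$. It follows that $\int_\varepsilon^{b_0}|\Delta(b)|\,\dd b/b=o(\log(1/\varepsilon))$. Thus each set $\{|\Delta|>1/j\}$ has logarithmic density zero. The usual diagonal construction (the Koopman--von Neumann lemma) gives a set $\mathfrak B$ of logarithmic density one along which $\Delta\to0$. Now apply (\ref{defect}).
\end{proof}

\noindent\emph{Proof of Theorem \ref{main}:} It suffices to prove each assertion along sequences $b\downarrow0$ in $\mathfrak B$ for which $\Gamma_b\to\Gamma$ and $k/\sqrt b$ converges.

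By Lemmata \ref{LK} and \ref{nojump}, $\Gamma$ is a quadratic form. It is even in $\omega$ and invariant under signed permutations of the components of $k$. Hence
\[
m^2\,\Gamma(k,\omega)=\rho|k|^2+\kappa\omega^2,
\]
where $\rho=\lim\rho_b$ and $\kappa=\lim\kappa_b$. With (\ref{Gamma}), this is (i).

The upper bounds in (ii) are (\ref{upper}). By (\ref{IR}) and Lemma \ref{apriori} (ii),
\[
\frac1m+\Gamma(k,0)\ge|k|^2,\qquad\frac1m+\Gamma(0,\omega)\ge\frac{\omega^2}{8dS^2}.
\]
Letting $|k|,\omega\to\infty$ gives the lower bounds.

By (ii), $\Omega=\Omega_b(k)$ is of exact order $\sqrt b$. Let $\hat\mu$ be the law of $\nu/\Omega$ under the probability measure $\mu_{b,k}/\chi_b(k,0)$. By (i), $\chi_b(k,0)=(1+o(1))\,m^2/(\kappa_b\Omega^2)$. So Lemma \ref{apriori} (ii) shows that $\hat\mu$ has a bounded second moment. By (i) and (\ref{chi}), for every $w>0$,
\[
\int\frac{\hat\mu(\dd\nu)}{\nu^2+w^2}=\frac1{w^2}\Big(1-\frac{\chi_b(k,w\Omega)}{\chi_b(k,0)}\Big)\longrightarrow\frac1{1+w^2}.
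\]
By uniqueness of Stieltjes transforms, $\hat\mu$ tends weakly to the unit mass at $1$. Thanks to the second--moment bound, so does $\nu\hat\mu(\dd\nu)$.

The image of $\cS_{b,k}$ under $\nu\mapsto\nu/\Omega$ is $\frac12\Omega\chi_b(k,0)\,\nu\hat\mu(\dd\nu)$. This proves (iii). Assertion (iv) follows, because weak convergence implies locally uniform convergence of Fourier transforms.\hfill$\blacksquare$

\appendix

\section{Lee--Yang Theorem for Driven Antiferromagnets}\label{app}

The method of this appendix is that of Asano \cite{Asa} and of Suzuki and Fisher \cite{SF}. We include the proof because we need complex, time--dependent transverse fields and insertions.

\subsection{Reduction to Spin One--Half}

Represent the spin at $x$ on the symmetric subspace of $2S$ spins $1/2$. Let $P$ be the product of the corresponding projections. For each constituent of the site $x$, choose the basis $\{|0\rangle,|1\rangle\}$ in which
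\[
n=\tfrac12\big(\sigma_z,\ \sigma_x,\ (-1)^x\sigma_y\big),\qquad\sigma_z|0\rangle=|0\rangle .
\]
For constituents of neighboring sites, $n\cdot n'=Q_0-1/4$, where $Q_0$ projects onto $(|00\rangle+|11\rangle)/\sqrt2$. Moreover, $P=\lim_{s\to\infty}\exp\big(s\sum(\mathrm{swap}-\mathbf 1)\big)$, where the sum runs over pairs of constituents of the same site. The projection $P$ commutes with all $n_x$.

\begin{lemma}[Positivity of the transverse correlation]\label{griff}\mbox{}\newline
$G_b(x,\tau)\ge0$ for all $x$ and $\tau$.
\end{lemma}
\begin{proof}
In the above basis, $P$, $n^2_x$ and $\e^{-\tau H_b}$, $\tau\geq0$, have non--negative entries. So the thermal correlation function is non--negative. Let $\beta\to\infty$.
\end{proof}

\subsection{Absence of Zeros}

\begin{proposition}[Lee--Yang theorem]\label{LY}\mbox{}\newline
Assume that the field in (\ref{Z}) satisfies $\Re h^1>|(\Im h^2,\Im h^3)|$ on $\Lambda\times[0,\beta]$. Insert into $\Tr U(\beta,0)$, at arbitrary times, finitely many factors
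\[
\exp\big(z_j(n^1_{x_j}\pm in^{c_j}_{x_j})\big),\qquad c_j\in\{2,3\},\quad\Re z_j>0 .
\]
Then the trace is not zero.
\end{proposition}
\begin{proof}
To an operator $A$ on finitely many spins $1/2$, attach the multi--affine polynomial $\sum_{\sigma,\sigma'}\langle\sigma|A|\sigma'\rangle\,v^\sigma w^{\sigma'}$. Let $\mathfrak L$ be the set of operators whose polynomial either vanishes identically or has no zero in the open unit polydisc. This set contains the identity. It is closed under scalar multiples, tensor products and, by Hurwitz's theorem, limits.

Asano's lemma \cite{Asa} states that if $c_0+c_1v+c_2w+c_3vw\ne0$ for $|v|,|w|<1$, then $c_0+c_3v\ne0$ for $|v|<1$. Apply it to each pair of contracted indices and let the new variables tend to $1$. This shows that $\mathfrak L$ is closed under products. Applied to the pairs $(v_i,w_i)$, the lemma also gives
\begin{equation}\label{trace}
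\Tr(Ar^{\mathcal N})\ne0\qquad\text{for }A\in\mathfrak L\setminus\{0\},\quad0<r<1,
\end{equation}
where $\mathcal N$ counts the spins in the state $|1\rangle$.

\emph{One--spin factors.} Let $Y=h\cdot n$ with $\Re h^1\ge|(\Im h^2,\Im h^3)|$. Then
\[
Y^*\sigma_z+\sigma_zY=\Re h^1-\Im h^2\,\sigma_y\pm\Im h^3\,\sigma_x\ge0 .
\]
So $\e^{sY}$, $s\ge0$, preserves the cone $\{\xi\in\mathbb C^2:|\xi_0|>|\xi_1|\}$. Hence $(1,v)\,\e^{sY}(1,w)^{\mathsf T}\ne0$ for $|v|,|w|<1$, that is, $\e^{sY}\in\mathfrak L$. This covers the fields and the insertions.

\emph{Two--spin factors.} For $s>0$, after relabeling the variables, the polynomials of $\e^{sQ_0}$ and $\e^{s\,\mathrm{swap}}$ both have the form
\[
c\,(1+v_1v_2)(1+v_3v_4)+c'(1+v_1v_3)(1+v_2v_4),\qquad c,c'>0 .
\]
The ratio of the two products is the cross ratio of the points $v_1,v_4$, which lie in the unit disc, and $-1/v_2,-1/v_3$, which lie outside it. It is negative only if the four points lie on a circle on which the first pair separates the second. This is impossible, because a circle meets the disc in a connected arc. So both operators belong to $\mathfrak L$.

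By the Trotter formula, $P\in\mathfrak L$, and so does the product $A$ of $P$ with the evolution and the insertions. Since these are invertible and commute with $P$, we have $A\ne0$. Thus (\ref{trace}) applies.

It remains to let $r\uparrow1$. Replace $h$ by $e_1+\theta(h-e_1)$. By convexity, the hypothesis holds for $\theta$ in a connected complex neighborhood of $[0,1]$. By Hurwitz's theorem, $\Tr A$, as a function of $\theta$ and the $z_j$, is either free of zeros or identically zero. At $\theta=0$ and $z_j\to0$ it tends to $\Tr\e^{-\beta H_1}>0$, which excludes the second case.
\end{proof}

\end{document}
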